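\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\newtheorem{corA}[thmA]{Corollary}
\numberwithin{equation}{section}

\def\QQ{\mathbb{Q}}
\def\ZZ{\mathbb{Z}}
\def\FF{\mathbb{F}}
\def\cO{\mathcal{O}}
\def\cC{\mathcal{C}}
\def\cL{\mathcal{L}}
\def\bG{\mathbf{G}}
\def\fl{\mathfrak{l}}
\def\fw{\mathfrak{w}}
\def\fp{\mathfrak{p}}
\def\fa{\mathfrak{a}}
\def\fb{\mathfrak{b}}
\def\rhob{\bar\rho}
\def\sU{\mathsf{U}}
\def\st{\mathrm{st}}
\def\Fr{\mathrm{Fr}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
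\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title{Selmer groups of Rankin--Selberg products at the edge of the critical strip}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\pi_1$ and $\pi_2$ be conjugate self-dual cuspidal automorphic representations of $\GL_{n_1}$ and $\GL_{n_2}$ over a CM field such that $\pi_1\boxplus\pi_2$ is regular algebraic, and let $\rho_1$, $\rho_2$ be their $p$-adic Galois representations. As $L(1,\pi_1^\vee\times\pi_2)\neq 0$, the Bloch--Kato conjecture predicts that the Selmer groups of $\Hom(\rho_2,\rho_1)$ and of its Tate dual vanish. We prove this in arbitrary rank when the residual representation has large image. No condition is imposed at $p$ or at the ramified places, and no Euler system is used. As an application, we treat products of symmetric powers of two Hilbert modular forms over any totally real field, for all but finitely many $p$.
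\end{abstract}

\maketitle

\section{Introduction}

Newton and Thorne \cite{NT1}, following Allen \cite{Al}, proved that the adjoint Selmer group of a conjugate self-dual automorphic Galois representation vanishes under a mild condition on its image. A'Campo, Hevesi, Thorne and Whitmore \cite{AHTW} have since replaced self-duality by purity. These theorems concern geometric extensions of an irreducible representation by itself. The Bloch--Kato conjecture \cite{BK} also predicts that there is no non-split geometric extension between two \emph{different} representations of the same weight. We prove this for conjugate self-dual automorphic representations with disjoint Hodge--Tate weights and large residual image.

\subsection{Rankin--Selberg products over CM fields}
Let $F$ be an imaginary CM field with maximal totally real subfield $F^+$. For $i=1,2$, let $\pi_i$ be a conjugate self-dual cuspidal automorphic representation of $\GL_{n_i}(\mathbb{A}_F)$. Suppose that $n:=n_1+n_2\geq 3$ and that $\pi_1\boxplus\pi_2$ is regular algebraic. Fix a prime $p$ and an isomorphism $\iota:\overline\QQ_p\to\mathbb{C}$. Let $\rho=\rho_1\oplus\rho_2$ be the representation of $G_F$ attached to $\pi_1\boxplus\pi_2$, and put
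$$V:=\Hom(\rho_2,\rho_1).$$
Then $V$ is pure of weight $0$, and $L(V^\vee(1),0)=L(1,\pi_1^\vee\times\pi_2)$. Regularity makes this value critical, and it is non-zero by Shahidi's theorem \cite{Sh}. So the conjecture predicts $H^1_f(F,V)=H^1_f(F,V^\vee(1))=0$.

\subsubsection{\bf Motivation}
When $n_1,n_2\geq 2$, the vanishing theorems at non-central points that we know of come from Euler systems for groups of small rank over $\QQ$. The main examples are $\GL_2\times\GL_2$, due to Kings, Loeffler and Zerbes \cite{KLZ}, and $\mathrm{GSp}_4\times\GL_2$, due to Loeffler and Zerbes \cite{LZ}. In arbitrary rank, Liu, Tian, Xiao, Zhang and Zhu \cite{LTXZZ} treat $\GL_n\times\GL_{n+1}$ at the central point, where the weight is $-1$. Congruences with endoscopic forms have been used in the opposite direction, to construct torsion Selmer classes (see \cite{BDS}).

The representation $V$ is a summand of $\ad\rho$, so one might hope to apply \cite{NT1} to $\rho$. This fails because a regular semisimple element of the image of $\rho$ has no fixed vector in $V$. Hence Taylor--Wiles primes have no effect on the corresponding part of the dual Selmer group.

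\subsubsection{\bf Main results}
Let $\rhob$ and $\bar V$ be the residual representations over $\overline\FF_p$, and let $\bar\epsilon$ be the mod $p$ cyclotomic character. Let $H$ be the image of $G_{F(\zeta_p)}$ in $\PGL_n(\overline\FF_p)$. We call a matrix \emph{regular} if it has $n$ distinct eigenvalues.

\begin{defi}
We say that $\rhob$ has large image if:
\begin{enumerate}
\item[(L1)] $\bar V$ is an irreducible $H$-module and $H^1(H,\bar V)=H^1(H,\FF_p)=0$,
\item[(L2)] every non-zero $H$-submodule of $\End(\rhob_1)\oplus\End(\rhob_2)$ contains a non-zero vector fixed by a regular element of $H$,
\item[(L3)] $[F(\zeta_p):F]>n$, and $\zeta_p$ does not lie in the field cut out by $\ad\rhob$,
\item[(L4)] for some $\sigma\in G_F$, the matrix $\rhob(\sigma)$ is regular and $\bar\epsilon(\sigma)$ is an eigenvalue of $\sigma$ on $\bar V$.
\end{enumerate}
\end{defi}

\begin{thmA}\label{thma}
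If $\rhob$ has large image, then $H^1_f(F,V)=0$ and $H^1_f(F,V^\vee(1))=0$.
\end{thmA}

\begin{corA}\label{corb}
Under the same hypothesis, every extension of $\rho_2$ by $\rho_1$ which is de Rham at the places above $p$ is split. Moreover $H^2(G_{F,S},V)=0$ for every finite set $S$ containing the $p$-adic and the ramified places, as predicted by Jannsen's conjecture.
\end{corA}

\begin{rem}
Conditions (L1)--(L3) are used to choose Taylor--Wiles primes, and (L4) provides one level raising prime. We do not assume that $\rho$ is ordinary or crystalline, that $p$ is unramified in $F$, or that $\pi_1\times\pi_2$ is automorphic. On the other hand, we do not obtain the result for small residual image or at the other critical points, and we do not address the exact formula for the $L$-value.
\end{rem}

\subsection{Hilbert modular forms}
For symmetric powers of Hilbert modular forms, the image is large for almost all $p$. This gives a statement with no hypothesis on Galois representations.

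\begin{thmA}\label{thmc}
Let $f$ and $g$ be non-CM Hilbert newforms over a totally real field $F^+$, of distinct parallel weights $k,l\geq 2$. Let $a,b\geq 1$ be integers such that $a(k-1)\equiv b(l-1)\pmod 2$ and
$$(a-2i)(k-1)\neq(b-2j)(l-1)\qquad\text{for all }0\leq i\leq a,\ 0\leq j\leq b.$$
Let $V$ be the Tate twist of $\Sym^a\rho_{f,\iota}\otimes\Sym^b\rho_{g,\iota}$ of weight $0$. Then, for all but finitely many $p$ and all $\iota$,
$$H^1_f(F^+,V)=H^1_f(F^+,V(1))=0.$$
\end{thmA}

\begin{rem}
The numerical conditions say that the edge of the critical strip is a critical integer. To our knowledge, the theorem is new already for $a=b=1$ when $F^+\neq\QQ$.
\end{rem}

\subsection{Outline of the proof of main results}
Conjugation by $\diag(1_{n_1},-1_{n_2})$ defines an involution of the polarized deformation ring of $\rhob$. Its even part is generated by traces and acts on automorphic forms (\cite{Th}, \cite{ANT}). A class in $H^1_f(F,V)$ is an odd tangent vector at $\rho$.

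The odd part of the dual Selmer group cannot be killed, so the patched deformation ring has relations. We choose the Taylor--Wiles primes so that these relations are \emph{generic}: their coefficients become independent variables. This is a Chebotarev condition in a two-step nilpotent extension. We also allow monodromy at one further prime $w$. At a suitable point, the patched ring then has the form
$$E[[y_0,\dots,y_h,u,\mu_{ji},\dots]]\Big/\Big(uy_0,\ \sum_{i=0}^h\mu_{ji}y_i\ \ (1\leq j\leq h)\Big),$$
with the $y_i$ odd and $h\geq\dim H^1_f(F,V)$.

Endoscopic transfer and multiplicity one show that the patched module of level prime to $w$ lives on the reducible component $y=0$. We then use the self-duality of patched modules twice. As $u$ is not a square, the module with level at $w$ must also live on the component $u=0$. There it gives a square root of the canonical bundle, and no such square root exists if $h\geq 1$.

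Several ingredients have precedents. The relation $uy_0=0$ goes back to Boston \cite{Bos}, and Deo \cite{D} turned both factors into coordinates for reducible residual representations of rank two. Cup products are used to describe relations in pseudo-deformation rings in \cite{WWE}. Dotto and Thorne \cite{DT} also patch without killing the dual Selmer group, by a different method. The composite of the degeneracy map with its adjoint is Ribet's tool for raising the level \cite{Ri}. The idea of playing self-duality of a patched module against a divisor class group is due to Manning \cite{Ma}.

\subsection{Wayfinding}
Section~\ref{prelimsec} contains the automorphic input and the definition of the deformation rings. Their presentation is found in \S\ref{relsec}, and the patched modules are built in \S\ref{patchsec}. Theorem~\ref{thma} and Corollary~\ref{corb} are proved in \S\ref{proofsec}, and Theorem~\ref{thmc} in \S\ref{hilbsec}.

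\subsection{Notations and conventions}
Let $E/\QQ_p$ be a finite extension with ring of integers $\cO$ and residue field $\FF$, which we enlarge when necessary. Frobenius elements are geometric, and the local Langlands correspondence has the Tate normalization. If a place $v$ of $F^+$ splits in $F$, we fix a place of $F$ above it and write $F_v$, $G_v$, $\Fr_v$ and $q_v$ for the completion, the decomposition group, a Frobenius lift and the size of the residue field. For a finite set $\Sigma$ of such places, $G_\Sigma$ is the Galois group over $F^+$ of the maximal extension of $F$ unramified outside $\Sigma$.

Cochains are continuous and $\partial$ is the coboundary. For matrix valued cochains, $[\alpha\cup\beta]$ and $\langle\alpha\cup\beta\rangle$ are the cup products formed with the Lie bracket and with the trace form. By (L3), $p$ is odd. A ring $R$ with an involution is written $R=R^+\oplus R^-$, and elements of $R^+$ and $R^-$ are called even and odd.

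\section{Preliminaries}\label{prelimsec}

We assume until \S\ref{hilbsec} that $\rhob$ has large image.

\subsection{Definite unitary groups}
We may replace $F^+$ by a soluble totally real extension which is linearly disjoint from the field cut out by $\rhob$ and $\bar\epsilon$. This preserves our hypotheses, and $H^1_f(F,V)$ can only grow. So, by \cite[\S4.1]{CHT}, we may assume the following.
\begin{enumerate}
\item $F/F^+$ is unramified at all finite places.
\item There is a finite set $S$ of places split in $F$, containing those above $p$, outside which the $\pi_i$ are unramified. For $v\in S$, the $\pi_{i,v}$ have Iwahori fixed vectors and $\rhob|_{G_v}$ is trivial.
\item There are characters $\chi_i$, crystalline above $p$ and unramified elsewhere, such that $\rho_i\otimes\chi_i$ is attached to a regular algebraic conjugate self-dual cuspidal representation $\pi_i^0$.
\end{enumerate}

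Let $\bG=\bG_n$ be the unitary group over $F^+$ of the form $\sum_{i=1}^n z_i\bar z_i$, and let $K_v$ be its group of integral points at a finite place $v$. We only consider automorphic representations which are $K_v$-spherical at all inert places and have the weight determined by $\pi_1\boxplus\pi_2$.

We use the endoscopic classification for generic parameters of pure inner forms of unitary groups (\cite[Theorem 2.5.2]{Mok}, \cite[Theorem 1.7.1]{KMSW}). The results which these references leave to later work are supplied in \cite{AGIKMS} and \cite{HD}. For the Galois representations, their purity and local-global compatibility at all finite places, see \cite{Ca1} and \cite{Ca2}.

\begin{prop}\label{multprop}
After a further quadratic base change, the following hold.
\begin{enumerate}
\item Let $\sigma$ be an automorphic representation of $\bG$ whose Galois representation $\rho_\sigma$ has semisimplified reduction $\rhob$. Then $\sigma$ is determined by $\rho_\sigma$, has multiplicity one, and is tempered at the split places.
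\item Let $\Pi_1,\Pi_2$ be conjugate self-dual, cuspidal and unramified at the inert places, with $\Pi_{i,\infty}\simeq\pi_{i,\infty}$. Then $\Pi_1\boxplus\Pi_2$ is the base change of such an automorphic representation of $\bG$.
\end{enumerate}
The analogues for $\bG_{n_i}$, $\pi_i^0$ and cuspidal $\Pi$ hold as well.
\end{prop}
\begin{proof}
By (L1), $\rhob_1$ and $\rhob_2$ are irreducible and are not twists of each other. So the base change of $\sigma$ is cuspidal or a sum of two cuspidal representations. Its local packets are singletons at split places, and they contain one spherical member at inert places. The first part and the last assertion now follow from the multiplicity formula.

For the second part, fix a pure inner twist defining $\bG$ and a Whittaker datum. The formula says that the required member of the packet of $\Pi_1\boxplus\Pi_2$ is automorphic if and only if a product of local signs $\prod_v\varepsilon_v$ equals $1$. At a split place, $\varepsilon_v=1$. At an infinite place, $\varepsilon_v$ depends only on the $\pi_{i,v}$ and on the fixed data. At an inert place, the fundamental lemma and the endoscopic character identity show that $\varepsilon_v$ depends only on $n_1$, $n_2$ and the fixed data at $v$. It equals $1$ when these data are unramified, which is the case outside a finite set $S_0$ of inert places.

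Now base change all the data to $F^+(\sqrt\ell)$. Here $\ell\equiv1\pmod 8$ is a large prime which splits completely in $F$ and is a square modulo the odd rational primes below $S_0$. This extension is unramified at all inert places, and it is split at $S_0$ and at infinity. So the signs which may be non-trivial occur in equal pairs.
\end{proof}

\subsection{Parahoric Hecke operators}\label{parasec}
Let $v\notin S$ be split. Let $U_0(v)\subset K_v=\GL_n(\cO_{F_v})$ consist of the matrices whose last row is congruent to $(0,\dots,0,*)$. The last diagonal entry maps $U_0(v)$ onto the maximal $p$-quotient $\Delta_v$ of the multiplicative group of the residue field. Let $U_1(v)$ be the kernel. Put $t_v=\diag(1,\dots,1,\varpi_v)$, where $\varpi_v$ is a uniformizer, and let $\sU_v$ be the Hecke operator of $t_v$. Note that $t_v^{-1}U_i(v)t_v$ is the transpose of $U_i(v)$.

A generic representation with $U_1(v)$-fixed vectors is of one of three kinds (see \cite[\S3.1]{CHT}).
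\begin{enumerate}
\item It is unramified. The invariants have dimension $n$, and the eigenvalues of $\sU_v$ are the Frobenius eigenvalues $\alpha_1,\dots,\alpha_n$.
\item Its parameter is a sum of characters, exactly one of which is ramified. The invariants form a line, on which $\sU_v$ and $\Delta_v$ act through that character.
\item Its parameter is a sum of unramified characters and one Steinberg block with Frobenius eigenvalues $\alpha$ and $q_v\alpha$. The invariants form a line, on which $\sU_v=\alpha$.
\end{enumerate}

\begin{lem}\label{heckelem}
In the first case, suppose that the $\alpha_i$ are distinct. Let $f$ be a spherical vector and let $f_i$ be its projection to the $\alpha_i$-eigenspace of $\sU_v$. Then
$$[K_vU_0(v)]f_i=\prod_{j\neq i}\frac{q_v\alpha_i-\alpha_j}{\alpha_i-\alpha_j}\,f,\qquad [K_vt_v^{-1}U_0(v)]f_i=q_v^{n-1}\alpha_i^{-1}[K_vU_0(v)]f_i .$$
\end{lem}
\begin{proof}
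Counting cosets gives $[K_vU_0(v)]\sU_v^mf=q_v^{n-1}[K_vt_v^mK_v]f$ for $m\geq1$. By Macdonald's formula \cite[V.3]{Mac}, this equals $\sum_i\alpha_i^m\prod_{j\neq i}\frac{q_v\alpha_i-\alpha_j}{\alpha_i-\alpha_j}f$, which proves the first identity. As $t_v^{-1}U_0(v)t_v\subset K_v$, we have $[K_vt_v^{-1}U_0(v)]\sU_v=q_v^{n-1}[K_vU_0(v)]$. This gives the second.
\end{proof}

\subsection{Some Galois cohomology}
By \cite{BC}, each $\rho_i$ preserves a symmetric pairing. So $\rho$ extends to a block diagonal homomorphism $r_\rho:G_S\to\mathcal{G}_n(\cO)$, where $\mathcal{G}_n$ is the group of \cite[\S2.1]{CHT}. Let $\bar r$ be its reduction. We have
$$\ad\bar r=\fl\oplus\fw,$$
where $\fl$ consists of the diagonal blocks and $\fw$ of the off-diagonal blocks. Thus $\fw$ is induced from $\bar V$, and $[\fw,\fw]\subset\fl$. Complex conjugations fix subspaces of dimension $\sum_i n_i(n_i-1)/2$ in $\fl$ and $n_1n_2$ in $\fw$.

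Fix $N\geq1$, and let $L$ be generated over $F(\zeta_{p^N})$ by the field cut out by $\ad\rhob$. Since $H$ has no quotient of order $p$, it is also the image of $G_{F(\zeta_{p^N})}$. By (L3), there is $z\in G_F$ such that $\rhob(z)$ is scalar and $\bar\epsilon(z)\neq1$. Its image in $\Gal(L/F)$ is central.

\begin{lem}\label{bracketlem}
Let $\Sigma\supset S$ be finite.
\begin{enumerate}
\item Restriction to $G_L$ is injective on $H^1(G_\Sigma,\fw)$ and on $H^1(G_\Sigma,\ad\bar r(1))$.
\item Let $\kappa=\sum_i\xi_i\otimes\phi_i$ be a non-zero element of $H^1(G_\Sigma,\fw)\otimes H^1(G_\Sigma,\fw(1))$. Then there are $g,g'\in G_L$ such that $\phi_i(g)=\xi_i(g')=0$ for all $i$ and $\sum_i[\xi_i(g),\phi_i(g')]\neq0$.
\end{enumerate}
\end{lem}
\begin{proof}
The group $H^1(L/F^+,\fw)=H^1(L/F,\bar V)$ vanishes by (L1). The group $H^1(L/F^+,\ad\bar r(1))$ vanishes because $z$ acts by a non-trivial scalar. This proves the first part.

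The module $\fw$ is either absolutely irreducible or a sum of two non-isomorphic absolutely irreducible modules. We claim that $[\fw',\fw'']\neq0$ for any irreducible summands $\fw',\fw''$. This is clear in the first case. In the second case, $\fw'$ and $\fw''$ are the graphs of isomorphisms $\theta',\theta'':\bar V\to\Hom(\rhob_1,\rhob_2)$. By symmetry, we may suppose $n_1\geq2$. The upper left block of a bracket is $b'\theta''(b'')-b''\theta'(b')$, with $b',b''\in\bar V$. Fix $b''$ of rank one, and let $b'$ run over the maps into a line other than the image of $b''$. If the block always vanished, then $b'\theta''(b'')=0$ for all these $b'$. This gives $\theta''(b'')=0$, a contradiction.

Choose bases $(\xi_i)$ and $(\phi_j)$ of the two cohomology groups, with each $\xi_i$ valued in a summand $\fw_i$ and each $\phi_j$ in a summand $\fw'_j(1)$. Let $X\subset\prod_i\fw_i$ and $X'\subset\prod_j\fw'_j(1)$ be the images of $G_L$ under $(\xi_i)$ and $(\phi_j)$. By the first part and Schur's lemma, $X$ and $X'$ span these products over $\FF$. The joint image of $G_L$ is stable under $z$, which acts on it by $(1,\bar\epsilon(z))$. So the joint image is $X\times X'$. Write $\kappa=\sum\kappa_{ij}\xi_i\otimes\phi_j$. If the second part failed, bilinearity would give $\kappa_{ij}[\fw_i,\fw'_j]=0$ for all $i,j$. By the claim, $\kappa$ would be zero.
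\end{proof}

\begin{lem}\label{wlem}
There is a split place $w\notin S$ with the following properties.
\begin{enumerate}
\item $\rhob(\Fr_w)$ is regular, and there are eigenvalues $\bar\alpha_1$ of $\rhob_1(\Fr_w)$ and $\bar\alpha_n$ of $\rhob_2(\Fr_w)$ with $\bar\alpha_n=q_w\bar\alpha_1$.
\item There is a space $\Phi\subset Z^1(G_S,\fw(1))$ of cocycles vanishing on $G_w$ which maps isomorphically to $H^1(G_{S\cup\{w\}},\fw(1))$.
\end{enumerate}
\end{lem}
\begin{proof}
Each class in $H^1(G_S,\fw(1))$ has a unique representative vanishing at $z$. Let $\Phi$ be the space of these representatives. Take $\sigma$ as in (L4), and put $g=z\sigma z^{-1}\sigma^{-1}\in G_L$. For $\phi\in\Phi$, we have $\phi(g)=(\bar\epsilon(z)-1)\phi(\sigma)$. So there is an integer $m$ with $\phi(g^m\sigma)=0$ for all $\phi\in\Phi$. By Chebotarev's theorem, we can choose $w$ with $\Fr_w$ close to $g^m\sigma$. As $\Fr_w$ has no fixed vector in $\fw$, every class in $H^1(G_w,\fw(1))$ is unramified. Hence adding $w$ to $S$ does not enlarge the global cohomology group.
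\end{proof}

We fix $w$ and $\Phi$, and put $\Sigma=S\cup\{w\}$ and $d=\dim\Phi$. We choose the basis so that $\rhob(\Fr_w)=\diag(\bar\alpha_1,\dots,\bar\alpha_n)$.

\subsection{Deformation rings}\label{defsec}
A \emph{Taylor--Wiles set of level $N$} is a finite set $Q$ of split places outside $\Sigma$ such that $q_v\equiv1\pmod{p^N}$ and $\rhob(\Fr_v)$ is regular, together with a choice of eigenvalue $\bar\alpha_v$ for each $v\in Q$. Let $e_v\in\fl$ be the projector onto its eigenline, and put $\Delta_Q=\prod_{v\in Q}\Delta_v$.

The representation $\bar r$ is Schur in the sense of \cite[\S2.1]{CHT}. So there is a universal ring $R_Q$ for its deformations to $G_{\Sigma\cup Q}$ which have the multiplier of $r_\rho$ and satisfy the following conditions.
\begin{enumerate}
\item At $v\in Q$, the deformation is the sum of an unramified representation and a character lifting $\bar\alpha_v$. This character gives a map $\cO[\Delta_Q]\to R_Q$.
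\item At $w$, in an eigenbasis for $\Fr_w$, inertia acts through matrices of the form $1+xE_{1n}$, where $E_{1n}$ is the elementary matrix.
\end{enumerate}

Conjugation by $\eta=\diag(1_{n_1},-1_{n_2})$ defines an involution of $R_Q$. By \cite[Proposition 3.2]{ANT}, the ring $R_Q^+$ is topologically generated by the coefficients of the characteristic polynomials of elements of $G_F$. As $p$ is odd, we can choose a universal lift $r$ on which the involution acts as conjugation by $\eta$, and such that $r(\Fr_w)=\diag(\alpha_1,\dots,\alpha_n)$. A fixed generator of the tame inertia at $w$ then maps to $1+x_0E_{1n}$, with $x_0$ odd. Put
\begin{equation}\label{udef}
u=q_w^{n-1}\alpha_1^{-1}\prod_{j\neq1}\frac{q_w\alpha_1-\alpha_j}{\alpha_1-\alpha_j}\in R_Q^+ .
\end{equation}
This is a unit times $q_w\alpha_1-\alpha_n$. So the tame relation gives $ux_0=0$.

Let $R_S$ be the completed tensor product of the unrestricted lifting rings of the trivial representations $\rhob|_{G_v}$, $v\in S$. It also has an involution. For $v\in S$, let $\gamma_v$ be a generic \emph{block diagonal} matrix congruent to $1$. We write $R_Q[[\gamma]]$ for the ring obtained by adjoining the entries of the $\gamma_v-1$ as even variables. The lifts $\gamma_vr|_{G_v}\gamma_v^{-1}$ define an equivariant map $R_S\to R_Q[[\gamma]]$.

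Let $J\subset R_S$ be the ideal cutting out, at each $v\mid p$, Kisin's ring of semistable lifts with the Hodge type of $\rho$ \cite{Ki}. This condition is invariant under conjugation, so it defines a quotient $R_Q^{\st}$ of $R_Q$. As $\rho$ is pure, \cite[\S1.2]{Al} shows that $(R_S/J)[1/p]$ is regular at every point given by block diagonal conjugates of the $\rho|_{G_v}$. The tangent space there has dimension $|S|n^2+[F^+:\QQ]n(n-1)/2$. Applying the same result to $\rho_1$ and $\rho_2$, we find that its even and odd parts have dimensions
\begin{equation}\label{locdim}
|S|(n_1^2+n_2^2)+[F^+:\QQ]\sum_i\frac{n_i(n_i-1)}{2}\qquad\text{and}\qquad 2|S|n_1n_2+[F^+:\QQ]n_1n_2 .
\end{equation}

\section{Relations in the deformation ring}\label{relsec}

For $v\in Q$, we have $H^*(G_v,\fw)=0$. So the odd tangent space of $R_Q$ over $\FF$ does not depend on $Q$. It is the space
$$\Xi=\{\xi\in Z^1(G_\Sigma,\fw):\ \xi(\Fr_w)=0,\ \xi(I_w)\subset\FF E_{1n}\},$$
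which injects into $H^1(G_\Sigma,\fw)$. Let $\Xi_0\subset\Xi$ consist of the cocycles vanishing on $G_v$ for all $v\in S$.

Let $T$ be the even tangent space of $R_Q[[\gamma]]$ relative to $R_S$. Its elements give pairs $(\tau,a)$ with $a=(a_v)\in\fl^S$ and $\tau\in Z^1(G_{\Sigma\cup Q},\fl)$. The cocycle $\tau$ vanishes on $G_v$ for $v\in S$, is unramified at $w$, and maps the inertia group at $v\in Q$ into $\FF e_v$. Every such pair is equivalent to a unique element of $T$ under $(\tau,a)\sim(\tau+\partial b,a+b)$, $b\in\fl$.

\subsection{The choice of Taylor--Wiles primes}
Let $\kappa=\sum_i\xi_i\otimes\phi_i\in\Xi\otimes\Phi$. Define
$$\omega_\kappa=\sum_i[\xi_i\cup\phi_i]\in Z^2(G_\Sigma,\fl(1)).$$
This cocycle vanishes on $G_w$. For $v\in Q$, there are unique $b_{i,v}\in\fw$ with $\xi_i|_{G_v}=\partial b_{i,v}$. The cochain $\psi_{\kappa,v}=\sum_i[b_{i,v}\cup\phi_i]$ on $G_v$ then satisfies $\partial\psi_{\kappa,v}=\omega_\kappa|_{G_v}$.

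Let $\cC$ be the space of pairs $(\kappa,\beta)$ with $\beta\in C^1(G_\Sigma,\fl(1))$ and $\partial\beta=\omega_\kappa$, modulo the pairs $(0,\partial b)$. It has finite dimension, say $s$, and it contains $H^1(G_\Sigma,\fl(1))$. For $v\in Q$, the cochain $\psi_{\kappa,v}-\beta$ is an unramified cocycle on $G_v$. We define a linear form on $\cC$ by
$$\lambda_v(\kappa,\beta)=\tr\big(e_v\cdot(\psi_{\kappa,v}-\beta)(\Fr_v)\big).$$
We call $Q$ \emph{separating} if the $\lambda_v$ have no common non-trivial zero. On the subspace $\kappa=0$, this is the usual Taylor--Wiles condition.

\begin{prop}\label{twprop}
For every $N$, there is a separating set $Q_N$ of level $N$ with $s$ elements.
\end{prop}
\begin{proof}
It suffices to find, for a given $(\kappa,\beta)\neq0$, infinitely many $v$ with $\lambda_v(\kappa,\beta)\neq0$. Let $L'/L$ be the extension cut out by the $\xi_i$ and $\phi_i$, with $L'=L$ if $\kappa=0$. For $g_0\in G_{L'}$ and any $\sigma$, we have $\omega_\kappa(g_0,\sigma)=\omega_\kappa(\sigma,g_0)=0$. Hence
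$$\beta(g_0\sigma)=\beta(g_0)+\beta(\sigma),\qquad\beta(\sigma g_0\sigma^{-1})=\sigma\beta(g_0).$$
So $\beta(G_{L'})$ spans a submodule of $\fl(1)$.

This submodule is non-zero. If $\kappa=0$, this is the first part of Lemma~\ref{bracketlem}. Otherwise take $g,g'$ as in the second part. Their commutator $g_0=gg'g^{-1}g'^{-1}$ lies in $G_{L'}$, and
$$\beta(g_0)=\beta(gg')-\beta(g'g)=\omega_\kappa(g',g)-\omega_\kappa(g,g')=-\sum_i[\xi_i(g),\phi_i(g')]\neq0.$$

By (L2), there are $\sigma\in G_{F(\zeta_{p^N})}$ with $\rhob(\sigma)$ regular, a projector $e$ onto one of its eigenlines, and $g_0\in G_{L'}$ such that $\tr(e\beta(g_0))\neq0$. Replacing $\sigma$ by $g_0\sigma$ does not change $\xi_i(\sigma)$, $\phi_i(\sigma)$ or the action on $\ad\bar r$. So the expression
$$\tr\Big(e\cdot\Big(\sum_i[(\sigma-1)^{-1}\xi_i(\sigma),\phi_i(\sigma)]-\beta(\sigma)\Big)\Big)$$
is non-zero for one of $\sigma$ and $g_0\sigma$. Now apply Chebotarev's theorem.
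\end{proof}

\subsection{A reciprocity law}
Let $(\tau,a)$ be a pair as above and let $\kappa\in\Xi\otimes\Phi$. As $H^3(G_{\Sigma\cup Q},\FF(1))=0$, there is a $2$-cochain $\Upsilon$ with $\partial\Upsilon=\langle\tau\cup\omega_\kappa\rangle$. Put
\begin{equation}\label{Bdef}
B(\tau,a;\kappa)=\sum_{v\in S}\inv_v\big(\Upsilon-\langle a_v\cup\omega_\kappa\rangle\big)+\inv_w(\Upsilon)+\sum_{v\in Q}\inv_v\big(\Upsilon+\langle\tau\cup\psi_{\kappa,v}\rangle\big).
\end{equation}
Each argument is a local $2$-cocycle. The sum is independent of $\Upsilon$, because the invariants of a global class add up to zero. It does not change if we replace $(\tau,a,\Upsilon)$ by $(\tau+\partial b,a+b,\Upsilon+\langle b\cup\omega_\kappa\rangle)$. So we get a linear map $B:\Xi\otimes\Phi\to T^\vee$.

For $\phi\in\Phi$, choose an odd element $x'_\phi\in R_S$ whose differential is the linear form $\sum_{v\in S}\inv_v\langle\,\cdot\cup\phi\rangle$ on $\bigoplus_{v\in S}\Hom(G_v,\fw)$. Write $R=R_Q[[\gamma]]$. Let $\fa\subset R^+$ be the ideal generated by the maximal ideal of $R_S^+$, by $(R^-)^2$, and by the square of the maximal ideal of $R^+$. Thus $R^+/\fa=\FF\oplus T^\vee$.

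\begin{prop}\label{recprop}
Let $\xi_0,\dots,\xi_l$ be a basis of $\Xi$, and let $x_0,\dots,x_l\in R^-$ have the dual basis as differentials. Then, for every $\phi\in\Phi$,
$$x'_\phi+\sum_iB(\xi_i\otimes\phi)\,x_i=0\qquad\text{in }R^-/\fa R^-.$$
\end{prop}
\begin{proof}
Put $C^-=R^-/\fa R^-$. Modulo $\fa$, we can write $r=(1+X)(1+\tau)\bar r$ and $\gamma_v=1+a_v$. Here $(\tau,a)$ is the universal pair with coefficients in $T^\vee$, and $X$ takes values in $\fw\otimes C^-$, with $X\equiv\sum_i\xi_ix_i$ modulo $T^\vee C^-$. As $r$ is a homomorphism, $X$ is a cocycle for the action twisted by $\tau$. This means that $\partial X=-[\tau\cup X]$.

Write $\omega_i$ and $\psi_{i,v}$ for the cochains attached to $\xi_i\otimes\phi$. The invariance of the trace form gives $\partial\langle X\cup\phi\rangle=-\sum_i\langle\tau\cup\omega_i\rangle x_i$. Choose $\Upsilon_i$ with $\partial\Upsilon_i=\langle\tau\cup\omega_i\rangle$. Then $\langle X\cup\phi\rangle+\sum_i\Upsilon_ix_i$ is a global $2$-cocycle. We compute its local invariants.

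At $v\in S$, the framed lift is $1+X_v$ with $X_v=X+[a_v,X]$. So $\langle X\cup\phi\rangle=\langle X_v\cup\phi\rangle-\sum_i\langle a_v\cup\omega_i\rangle x_i$. The invariants of the terms $\langle X_v\cup\phi\rangle$ add up to $x'_\phi$.

At $w$, the cocycle $\phi$ vanishes.

At $v\in Q$, the twisted cohomology of $\fw\otimes C^-$ is zero. Hence $X=\partial b+[\tau\cup b]$ for some $b\equiv\sum_ib_{i,v}x_i$. So $\langle X\cup\phi\rangle$ differs from $\sum_i\langle\tau\cup\psi_{i,v}\rangle x_i$ by a coboundary.

The sum of all the invariants is zero, and comparison with \eqref{Bdef} gives the result.
\end{proof}

\begin{prop}\label{nondegprop}
If $Q$ is separating, then $B$ is injective and the image of $u$ in $T^\vee$ does not lie in the image of $B$.
\end{prop}
\begin{proof}
Let $T_0\subset T$ consist of the pairs for which $\tau|_{G_w}$ is a coboundary. Then $u$ vanishes on $T_0$. The forms $\lambda_v$ separate $H^1(G_\Sigma,\fl(1))$. So, by Poitou--Tate duality, we can prescribe the local classes of $\tau$ at $\Sigma$. In particular, $u$ is non-zero on $T$. It remains to show that $\kappa=0$ if $B(\kappa)$ vanishes on $T_0$.

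Take $\tau=0$ and $\Upsilon=0$, and let $a$ vary. Local duality shows that $\omega_\kappa$ is locally trivial at $S$, and it is zero at $w$. Next let $\tau$ be any cocycle on $G_\Sigma$ which is locally trivial at $\Sigma$, and choose $\Upsilon$ on $G_\Sigma$. The terms at $Q$ in \eqref{Bdef} are then unramified, so they vanish. Up to sign, what remains is Tate's formula for the perfect pairing between the locally trivial classes in $H^1(G_\Sigma,\fl)$ and in $H^2(G_\Sigma,\fl(1))$ (see \cite[I.4]{Mi}). Hence $\omega_\kappa=\partial\beta$ for a cochain $\beta$ on $G_\Sigma$.

For an arbitrary $(\tau,a)\in T_0$, we may now take $\Upsilon=-\langle\tau\cup\beta\rangle$. The terms at $\Sigma$ become coboundaries, and
$$0=B(\tau,a;\kappa)=\sum_{v\in Q}\inv_v\langle\tau\cup(\psi_{\kappa,v}-\beta)\rangle .$$
Up to a non-zero constant, the term at $v$ is $\lambda_v(\kappa,\beta)$ times the ramification of $\tau$ at $v$. By Poitou--Tate duality, there is $\beta'\in Z^1(G_\Sigma,\fl(1))$ with $\lambda_v(\kappa,\beta)=\tr(e_v\beta'(\Fr_v))$ for all $v\in Q$. So $(\kappa,\beta+\beta')$ is killed by every $\lambda_v$. Therefore $\kappa=0$.
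\end{proof}

\subsection{A presentation of the deformation ring}
\begin{thm}\label{presthm}
There are a power series ring $A_0$ over $R_S$ in odd variables, generators $x_1,\dots,x_l,x'_1,\dots,x'_d$ of the $A_0^+$-module $A_0^-$, and a power series ring
$$A=A_0[[x_0,\,u,\,(m_{ji})_{1\leq j\leq d,\ 0\leq i\leq l},\,z_1,\dots,z_e]],$$
in which $x_0$ is odd and the other new variables are even, with the following property. For every $N$, there is an equivariant surjection of $R_S$-algebras $A\to R_{Q_N}[[\gamma]]$ which sends $x_0$ and $u$ to the elements of \S\ref{defsec} and kills
$$ux_0\qquad\text{and}\qquad f_j:=x'_j+\sum_{i=0}^lm_{ji}x_i\quad(1\leq j\leq d).$$
The numbers of even and odd variables of $A$ over $R_S$ are
\begin{equation}\label{globdim}
s-[F^+:\QQ]\sum_i\frac{n_i(n_i-1)}{2}\qquad\text{and}\qquad d+1-2|S|n_1n_2-[F^+:\QQ]n_1n_2 .
\end{equation}
\end{thm}
\begin{proof}
The relative tangent space of $R_{Q_N}[[\gamma]]$ over $R_S$ is $T\oplus\Xi_0$. The dual Selmer group for $T$ is zero, and that for $\Xi_0$ is $\Phi$. The global invariants of $\fl$, $\fw$ and their twists vanish. So the Greenberg--Wiles formula shows that $\dim T$ and $\dim\Xi_0$ are the numbers \eqref{globdim}.

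As $\Phi$ is trivial at $w$, Poitou--Tate duality gives two further facts. The differential of $x_0$ is non-zero on $\Xi_0$, and the image of $\Xi$ in $\bigoplus_{v\in S}\Hom(G_v,\fw)$ is the annihilator of $\Phi$.

Extend the differential of $x_0$ to a family of linear forms on $\Xi$ which restricts to a basis of $\Xi_0^\vee$. Let $A_0$ have one variable for each new form, and send it to an odd element with that differential. Let $x_1,\dots,x_l$ consist of these variables and of odd elements of $R_S$, chosen so that the differentials of $x_0,\dots,x_l$ are a basis of $\Xi^\vee$. Let $\xi_0,\dots,\xi_l$ be the dual basis. Let $\phi_1,\dots,\phi_d$ be a basis of $\Phi$, and put $x'_j=x'_{\phi_j}$. The ring $A_0$, the $x_i$ and the $x'_j$ do not depend on $N$.

Adjoin $x_0$ and $\dim T$ even variables to get a surjection $A\to R_{Q_N}[[\gamma]]$. An odd tangent vector of $A$ killed by all the $x'_j$ comes from $\Xi$, by the second fact above. So the $x_i$ and $x'_j$ generate $A^-$.

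Define $\fa_A\subset A^+$ in the same way as $\fa$. By Proposition~\ref{recprop}, the kernel contains the entries of a column vector
$$(1+P)\,x'+m'x,$$
where $P$ has entries in $\fa_A$, and $m'_{ji}\in A^+$ reduces to $B(\xi_i\otimes\phi_j)$ modulo $\fa_A$. Multiplying by $(1+P)^{-1}$, we get $x'+mx$ with $m\equiv m'\pmod{\fa_A}$. By Proposition~\ref{nondegprop}, the $m_{ji}$ and an even lift of $u$ are linearly independent in $T^\vee$. So we may take them to be among the even variables.
\end{proof}

We put
$$R_\infty=A/(J,ux_0,f_1,\dots,f_d),\qquad\delta=s+|S|(n_1^2+n_2^2).$$

\section{Patched modules}\label{patchsec}

\subsection{Modules of automorphic forms}
Consider the tensor product of the algebraic representation determined by $\pi_1\boxplus\pi_2$ and of the Steinberg representations of the finite general linear groups at the places of $S$. Let $\Lambda$ be a lattice in it which is stable under $\prod_{v\in S}K_v$. For an open subgroup $U$ of $\prod_vK_v$, let $\mathcal{S}(U)$ be the module of functions $f:\bG(F^+)\backslash\bG(\mathbb{A}^\infty)\to\Lambda$ such that $f(gk)=k_S^{-1}f(g)$ for $k\in U$. By (L3), the group $\bG(F^+)$ has no element of order $p$.

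Let $U$ be $U_1(v)$ at $v\in Q$ and $K_v$ elsewhere. Let $M_0(Q)$ be the summand of $\mathcal{S}(U)$ on which the spherical Hecke operators at split places have the residual eigenvalues given by $\rhob$, and on which $\sU_v$ has residual eigenvalue $\bar\alpha_v$ for $v\in Q$. Define $M_1(Q)$ in the same way, using $U_0(w)$ at $w$ and requiring $\sU_w$ to have residual eigenvalue $\bar\alpha_1$. We enlarge $E$ so that all Hecke eigenvalues in $M_0(\emptyset)$ and $M_1(\emptyset)$ lie in $\cO$.

\begin{prop}\label{modprop}
Let $i\in\{0,1\}$.
\begin{enumerate}
\item $M_i(Q)$ is an $(R_Q^{\st})^+$-module which is free over $\cO[\Delta_Q]$, with coinvariants $M_i(\emptyset)$. The ideal $x_0R_Q^-$ kills $M_0(Q)$.
\item $M_i(\emptyset)[1/p]$ is a direct sum of distinct characters of $R_\emptyset^+$. The character given by $\rho$ occurs for $i=0$.
\item There is an $R_Q^+$-linear injection $M_i(Q)\to\Hom_{\cO[\Delta_Q]}(M_i(Q),\cO[\Delta_Q])$ whose cokernel is killed by a power of $p$ independent of $Q$. There are mutually adjoint $R_Q^+$-linear maps $\Psi:M_0(Q)\to M_1(Q)$ and $\Psi^*:M_1(Q)\to M_0(Q)$ with $\Psi^*\Psi=u$ and $\Psi\Psi^*=u$.
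\item There is an $R_Q^+$-module $M'(Q)$ which is free over $\cO[\Delta_Q]$, with coinvariants $M'(\emptyset)$. It is killed by $(R_Q^-)^2$ and by the annihilator of $M_0(Q)$. The character given by $\rho$ occurs in $M'(\emptyset)$.
\end{enumerate}
\end{prop}
\begin{proof}
(1) Let $\sigma$ contribute to $M_i(Q)$. By \cite{BC} and \cite[Lemmas 2.1.5 and 2.1.7]{CHT}, the representation $\rho_\sigma$ extends, after conjugation, to a lift of $\bar r$. The components of $\sigma$ at $S$ have Iwahori fixed vectors. At $v\in Q$, the third case of \S\ref{parasec} cannot occur, since $q_v\equiv1\pmod p$ and $\rhob(\Fr_v)$ is regular. So local-global compatibility shows that the lift is a point of $R_Q^{\st}$, and that $x_0=0$ there if $i=0$. The ring $R_Q^+$ is generated by coefficients of characteristic polynomials. So it acts through the Hecke algebra, which is reduced, and $\Delta_Q$ acts by the diamond operators.

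Freeness holds because the stabilizers in $\bG(F^+)$ have order prime to $p$ (see \cite[\S3.3]{CHT}). The coinvariants are the corresponding forms of level $U_0(v)$ at $v\in Q$, and these are unramified at $Q$. By Lemma~\ref{heckelem}, projection to the $\bar\alpha_v$-parts followed by the trace is an automorphism of $M_i(\emptyset)$. So the projection is a split injection between modules of equal rank, and hence an isomorphism.

(2) A tempered representation of $\GL_n(F_v)$ with Iwahori fixed vectors contains the Steinberg representation of $K_v$ exactly once. At $w$, the relevant eigenspace is a line, by \S\ref{parasec}. The claim follows from Proposition~\ref{multprop}.

(3) Let $\theta$ be the involution of $\bG$ given by conjugating matrix entries. At split places, it is the inverse transpose. There is a bilinear form on $\Lambda$, perfect after inverting $p$, such that $(kx,\theta(k)y)=(x,y)$. Let $t$ be the product of the $t_v$ over the places where $U_v\neq K_v$, so that $\theta(U)=t^{-1}Ut$. Define
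$$\langle f,f'\rangle=\sum_{g\in\bG(F^+)\backslash\bG(\mathbb{A}^\infty)/U}\frac{\big(f(g),f'(\theta(g)t^{-1})\big)}{|\bG(F^+)\cap gUg^{-1}|}.$$
The denominators are units, so this pairing is perfect up to a power of $p$ depending only on $\Lambda$. At a split place outside $S$, the adjoint of $[UgU]$ is $[Ut\,{}^{\mathsf T}\!g\,t^{-1}U]$. All our Hecke operators are given by diagonal matrices, so they are self-adjoint. We can therefore restrict the pairing to $M_i(Q)$ and use the identification $\Hom_\cO(-,\cO)=\Hom_{\cO[\Delta_Q]}(-,\cO[\Delta_Q])$.

Let $\Psi$ be the inclusion followed by the projection onto $M_1(Q)$. Its adjoint is $[K_wt_w^{-1}U_0(w)]$. Lemma~\ref{heckelem} and \eqref{udef} give both identities on forms which are unramified at $w$. On the other forms, $\Psi^*$ and $u$ are both zero.

(4) Write $Q=Q_1\sqcup Q_2$, where $\bar\alpha_v$ is an eigenvalue of $\rhob_j$ for $v\in Q_j$. Let $M^{(j)}(Q_j)$ be the analogue of $M_0(Q)$ for $\bG_{n_j}$ and $\pi^0_j$, with the eigenvalues twisted by $\chi_j$. Put $M'(Q)=M^{(1)}(Q_1)\otimes_\cO M^{(2)}(Q_2)$. Its freeness and its coinvariants are obtained as in (1). By Proposition~\ref{multprop}, each pair of eigenforms transfers, after undoing the twists, to an eigenform in $M_0(Q)$. So the Hecke algebra of $M_0(Q)$ acts on $M'(Q)$. The corresponding lifts of $\bar r$ are block diagonal, so all odd elements vanish at them.
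\end{proof}

\subsection{Patching}
Let $S_\infty=\cO[[\ZZ_p^s]][[\gamma]]$, with augmentation ideal $\fb$. It is regular of dimension $\delta+1$. For each $N$, choose a surjection $\ZZ_p^s\to\Delta_{Q_N}$, and lift the resulting map $S_\infty\to R^{\st}_{Q_N}[[\gamma]]^+$ to $R_\infty^+$. Choose bases of $M_i(Q_N)[[\gamma]]$ and $M'(Q_N)[[\gamma]]$ lifting fixed bases of the modules for $Q=\emptyset$.

These data, together with the maps of Proposition~\ref{modprop} and the surjections $R_\infty\to R^{\st}_\emptyset$, are described by finitely many elements of compact rings. We pass to a subsequence along which they converge. We obtain a map $S_\infty\to R_\infty^+$, an equivariant surjection $R_\infty\to R_\emptyset^{\st}$, and $R_\infty^+$-modules $M_0$, $M_1$, $M'$ with the following properties.
\begin{enumerate}
\item[(P1)] They are finite free over $S_\infty$. Modulo $\fb$, they are the $R_\emptyset^+$-modules $M_0(\emptyset)$, $M_1(\emptyset)$, $M'(\emptyset)$.
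\item[(P2)] $x_0R_\infty^-$ kills $M_0$, and $(R_\infty^-)^2$ kills $M'$.
\item[(P3)] $M_i[1/p]\simeq\Hom_{S_\infty}(M_i,S_\infty)[1/p]$ as $R_\infty^+$-modules. There are mutually adjoint maps $\Psi$ and $\Psi^*$ between $M_0$ and $M_1$, and both composites are $u$.
\end{enumerate}
Let $\fp$ be the $\cO$-point of $R_\infty$ obtained from $r_\rho$. All odd elements vanish at $\fp$, and its image in $\Spec R_S$ is given by block diagonal conjugates of the $\rho|_{G_v}$. We use the same name for a point and for its image in $\Spec R_\infty^+$.

\begin{lem}\label{supplem}
For $i=0,1$, the module $M_i$ is Cohen--Macaulay, every component of its support has dimension $\delta+1$, and it has length one at each generic point. Exactly one component of $\Supp M_0$ contains $\fp$, and $(R_\infty^-)^2$ vanishes on that component.
\end{lem}
\begin{proof}
By (P1), $M_i$ is Cohen--Macaulay and each component of its support is finite and surjective over $\Spec S_\infty$. So each component contains a point $\mathfrak{q}$ above $\fb$. By Proposition~\ref{modprop}(2), the completion of $M_i$ at such a point is free of rank one over the completion of $S_\infty$ at $\fb$. Hence the support is regular at $\mathfrak{q}$, and $M_i$ is locally free of rank one on it near $\mathfrak{q}$. This proves everything except the last assertion.

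Let $f\in R_\infty^+$. Its characteristic polynomial on $M_0(Q_N)[[\gamma]]$ over $\cO[\Delta_{Q_N}][[\gamma]]$, evaluated at $f$, kills $M'(Q_N)[[\gamma]]$, by Proposition~\ref{modprop}(4). The same is true in the limit. So if $f$ kills $M_0$, it is nilpotent on $M'$. Thus $\Supp M'\subset\Supp M_0$. Now $\Supp M'$ has a component of dimension $\delta+1$ through $\fp$, and we conclude by (P2).
\end{proof}

\section{Vanishing of the Selmer group}\label{proofsec}

Suppose that $H^1_f(F,V)\neq0$. We will derive a contradiction.

\subsection{A point where the components meet}
Let $\fp^*$ be the $\cO$-point of $A$ at which $u$ and $m_{10},\dots,m_{d0}$ vanish, and which agrees with $\fp$ on $A_0$ and on the other variables. The relations are odd, so $\fp^*$ is a point of $R_\infty$. Let $\widehat R$ be the completed local ring of $R_\infty[1/p]$ at $\fp^*$.

\begin{lem}\label{locallem}
There are $h\geq1$ and an equivariant isomorphism
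$$\widehat R\simeq E[[y_0,\dots,y_h,\,u,\,(\mu_{ji})_{1\leq j\leq h,\ 0\leq i\leq h},\,\dots]]\Big/\Big(uy_0,\ \sum_{i=0}^h\mu_{ji}y_i\ \ (1\leq j\leq h)\Big),$$
where $y_0=x_0$, the $y_i$ are odd, and there are $\delta$ even variables in all.
\end{lem}
\begin{proof}
By \eqref{locdim} and \eqref{globdim}, the completion of $(A/J)[1/p]$ at $\fp^*$ is a power series ring in $\delta$ even and $d+1$ odd variables. Let $\mathcal{K}$ be the common kernel of the differentials of $f_1,\dots,f_d$ on its odd tangent space. The variable $x_0$ does not occur in these differentials. So $\dim\mathcal{K}=h+1$, where $h$ is the dimension of the odd tangent space of $R_\infty/(x_0)$ at $\fp^*$, or equally at $\fp$.

By Shapiro's lemma, a non-zero class in $H^1_f(F,V)$ gives a non-trivial odd first order deformation of $r_\rho$. It is unramified outside $S$ and semistable above $p$. After scaling, it is defined over the dual numbers over $\cO$. As $R_\infty\to R_\emptyset^{\st}$ is surjective, we get $h\geq1$.

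The differentials of the $f_j$ have rank $d-h$. So $d-h$ linear combinations of the $f_j$ can be used to eliminate odd variables, leaving $y_0=x_0,y_1,\dots,y_h$. The remaining relations are $\sum_k\nu_{jk}f_k$ for $1\leq j\leq h$, where the rows of $\nu$ are a basis of the linear relations among the differentials. They are odd and have no linear term. So they have the form $\sum_i\mu_{ji}y_i$, with $\mu_{ji}$ even and in the maximal ideal.

Now move the coordinates $m$ to first order in a direction $\dot m$, keeping all other coordinates fixed. The matrix $(\mu_{ji})$, viewed as a map $\mathcal{K}\to E^h$, changes by $\nu\dot m\,\mathrm{d}x|_{\mathcal{K}}$. The eliminated variables contribute only to second order. The map $\mathrm{d}x=(\mathrm{d}x_0,\dots,\mathrm{d}x_l)$ is injective on $\mathcal{K}$, because the $x_i$ and the $f_j$ generate $A^-$. The map $\nu$ is surjective. So every first order change of $(\mu_{ji})$ is obtained in this way, while $u$ stays constant. Hence $u$ and the $\mu_{ji}$ are part of a system of even coordinates.
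\end{proof}

Put $D=\widehat R/(y_0,\dots,y_h)=\widehat R^+/(\widehat R^-)^2$ and $Y=\widehat R/(u)$. The ring $D$ is regular of dimension $\delta$.

The ring $Y$ is a complete intersection of dimension $\delta$, and it is a domain. Indeed, in the affine scheme defined by the equations $\sum_i\mu_{ji}y_i=0$, the locus $y\neq0$ is a vector bundle over an irreducible base, and its complement has smaller dimension. So this scheme is an integral complete intersection. It is a cone, so its completion at the origin is also integral.

Let $\widehat M_i$ be the completion of $M_i[1/p]$ at $\fp^*$. Let $\widehat S$ be the completion of $S_\infty[1/p]$ at the point below $\fp^*$. Then $\widehat M_i$ is finite free over $\widehat S$ and satisfies the analogue of (P3). By Lemma~\ref{supplem}, $\widehat R^+$ acts on it through a reduced quotient, and it has length one at each generic point of its support. Here we use that reducedness is preserved by completion of excellent rings.

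\begin{lem}\label{oldlem}
$\widehat M_0$ is a free $D$-module of rank one.
\end{lem}
\begin{proof}
By Theorem~\ref{presthm}, we have $R_\infty/(x_0)=R'[[u,m_{10},\dots,m_{d0}]]$ for a ring $R'$ with involution. The points $\fp$ and $\fp^*$ agree on $R'$. By Lemma~\ref{locallem}, the local ring of $R_\infty/(x_0)$ at $\fp^*$ has dimension $\delta$, and so the same holds at $\fp$.

By (P2) and Lemma~\ref{supplem}, a component of $\Supp M_0$ through either point is therefore a component of $\Spec R'^+[[u,m_{10},\dots,m_{d0}]]$. Such a component is pulled back from $\Spec R'^+$. So it contains $\fp$ if and only if it contains $\fp^*$. Lemma~\ref{supplem} now shows that $\widehat M_0$ has support $\Spec D$. It is a maximal Cohen--Macaulay module of rank one over a regular local ring, so it is free.
\end{proof}

\subsection{Raising the level}
\begin{lem}\label{newlem}
The submodule $u\widehat M_1$ is killed by $(\widehat R^-)^2$, and $\Spec Y^+$ is a component of $\Supp\widehat M_1$.
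\end{lem}
\begin{proof}
The first claim follows from $u\widehat M_1\subset\Psi(\widehat M_0)$. So each component of $\Supp\widehat M_1$ is $\Spec D$ or $\Spec Y^+$.

Suppose that $\Spec Y^+$ does not occur. As $\Psi^*\Psi=u$ is non-zero on $\widehat M_0$, we have $\widehat M_1\neq0$. Hence $\widehat M_1$ is free of rank one over $D$. After choosing bases, the two self-dualities are given by two generators of the free $D$-module $\Hom_{\widehat S}(D,\widehat S)$, so they differ by a unit. If $\Psi$ is multiplication by $t\in D$, then $\Psi^*$ is multiplication by a unit times $t$. So $u$ is a unit times $t^2$. This is impossible, because $u$ is one of the variables of $D$.
\end{proof}

\subsection{The canonical bundle is not a square}
By Lemma~\ref{newlem}, the rings $Y^+$ and $Y$ are finite over $\widehat S$. As $Y$ is Cohen--Macaulay, it is free over $\widehat S$. Put $\omega=\Hom_{\widehat S}(Y^+,\widehat S)$.

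\begin{lem}\label{omegalem}
$\omega\simeq Y^-$ as a $Y^+$-module.
\end{lem}
\begin{proof}
As $Y$ is Gorenstein, $\Hom_{\widehat S}(Y,\widehat S)$ is free of rank one over $Y$. It has a generator whose parity is that of the socle of $Y/\mathfrak{m}_{\widehat S}Y$. This Artinian ring is a complete intersection, with $h+1$ odd variables and $h$ odd equations. All other variables and equations are even. Write the equations as linear combinations of the variables, with coefficients that are each even or odd as required. The determinant of the coefficients generates the socle \cite[Corollary 2.3.10]{BH}, and its parity is that of $(h+1)+h$. So the generator is odd, and the lemma follows on taking even parts.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thma}]
Let $\Omega\subset\Spec Y^+$ be the complement of the zero locus of $(Y^-)^2$. Its preimage in $\Spec Y$ is the locus $y\neq0$, which is regular by the Jacobian criterion. The involution acts freely there. So this preimage is an \'etale double cover of $\Omega$, and $\Omega$ is regular.

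Put $\overline M=\widehat M_1/u\widehat M_1$. By Lemma~\ref{newlem}, the modules $\widehat M_1$ and $\overline M$ agree away from $\Spec D$, and so do their $\widehat S$-duals. Thus $\overline M$ defines a maximal Cohen--Macaulay sheaf of rank one on $\Omega$, which is a line bundle $\cL$. We have $\Hom_{\widehat S}(\overline M,\widehat S)=\Hom_{Y^+}(\overline M,\omega)$. So the self-duality of $\widehat M_1$ and Lemma~\ref{omegalem} give
$$\cL^{\otimes2}\simeq Y^-|_\Omega .$$

As $h\geq1$, there is an equivariant surjection $Y\to Z:=E[[y_0,y_1]]$ which kills all the other variables. Let $\Omega_Z$ and $\widetilde\Omega_Z$ be the punctured spectra of $Z^+$ and $Z$. Then $\Omega_Z$ is a closed subscheme of $\Omega$, and $Y^-$ restricts to the line bundle $Z^-$ on it. The Picard group of $\widetilde\Omega_Z$ is trivial. Taking the norm along the double cover $\widetilde\Omega_Z\to\Omega_Z$, we see that the square of every line bundle on $\Omega_Z$ is trivial.

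Hence $Z^-$ has a nowhere vanishing section on $\Omega_Z$. This section is an odd unit of $\Gamma(\widetilde\Omega_Z,\cO_{\widetilde\Omega_Z})=Z$. But odd elements of $Z$ lie in its maximal ideal. This contradiction proves that $H^1_f(F,V)=0$.

Now return to the original field $F$. Neither $V$ nor $V^\vee(1)$ has non-zero invariants. So the Greenberg--Wiles formula gives
$$\dim H^1_f(F,V)-\dim H^1_f(F,V^\vee(1))=\sum_{v\mid p}\dim\big(D_{\mathrm{dR}}(V|_{G_v})/\mathrm{Fil}^0\big)-[F^+:\QQ]n_1n_2 .$$
By regularity, $0$ is not a Hodge--Tate weight of $V$. As $V^c\simeq V^\vee$, each conjugate pair of embeddings of $F$ contributes $n_1n_2$ to the sum. So the right side is zero.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{corb}]
At every finite place $v$, the Weil--Deligne representation of $V^\vee(1)$ is pure of weight $-2$. Hence $H^2(G_v,V)=0$ and $H^1_g(G_v,V)=H^1_f(G_v,V)$, where $H^1_g=H^1$ for $v\nmid p$. The second equality gives the first claim. By Poitou--Tate duality, the first equality shows that $H^2(G_{F,S},V)$ is dual to a subspace of $H^1_f(F,V^\vee(1))$.
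\end{proof}

\section{Applications to Hilbert modular forms}\label{hilbsec}

\begin{proof}[Proof of Theorem~\ref{thmc}]
Choose a CM field $F$, abelian over the given totally real field, over which the characters of $f$ and $g$ become trivial. Then $V|_{G_F}$ is self-dual with trivial determinant, and it suffices to prove the theorem over $F$.

By \cite{NT2} and base change, $\Sym^a\rho_f$ and $\Sym^b\rho_g$ are attached to cuspidal representations over $F$. After a Tate twist, they have the same multiplier. Twist both by one algebraic Hecke character, chosen as in \cite[\S4.1]{CHT} to make them conjugate self-dual in the normalization for $\GL_n$. We obtain $\rho_1$ and $\rho_2$ as in Theorem~\ref{thma}, with $n_1=a+1$, $n_2=b+1$ and $\Hom(\rho_2,\rho_1)=V$. The numerical conditions give regularity. It remains to check that the image is large when $p$ is large.

By \cite[Proposition 3.8]{Di}, the image of $\rhob_f$ lies, up to conjugation, between $\SL_2(\FF_q)$ and $\overline\FF_p^\times\GL_2(\FF_q)$ for a power $q$ of $p$. The same holds for $\rhob_g$ with some $q'$. By Goursat's lemma, there are two possibilities for the commutator subgroup of the joint image of $G_F$. Either it is $\SL_2(\FF_q)\times\SL_2(\FF_{q'})$, or its projective image is the graph of an isomorphism.

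In the second case, the whole projective image normalizes this graph. So the functions $\tr^2/\det$ of $\rhob_f$ and $\rhob_g$ on $G_F$ differ by a power of Frobenius. Suppose that this happened for infinitely many $p$. Then these functions would agree in characteristic zero for $g$ and some Galois conjugate $f'$ of $f$. So $\ad^0\rho_g$ and $\ad^0\rho_{f'}$ would be isomorphic on $G_F$. As $k\neq l$, their Hodge--Tate weights exclude this.

So, for large $p$, the projective image $\Gamma$ of $\rhob$ contains the image $H_0$ of $\SL_2(\FF_q)\times\SL_2(\FF_{q'})$ as a normal subgroup. This group is perfect, so $H_0\subset H$. On a subgroup of index at most $4$, every element of $\Gamma$ is an element of $H_0$ times a pair of scalars. The ratio of these scalars is an $n_1n_2$-th root of unity, as $\det\bar V=1$. Hence $[\Gamma:H_0]\leq4n_1n_2$. We may assume that $[F(\zeta_p):F]=p-1$ and that $p$ is large in terms of $a$ and $b$. Condition (L3) follows.

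The $H_0$-module $\bar V=\Sym^a\otimes\Sym^b$ is irreducible. Neither factor has invariants, so its first cohomology vanishes by the K\"unneth formula. As $[H:H_0]$ is prime to $p$, this gives (L1).

Put $m=(4n_1n_2)!$. The integers $a$ and $b$ are not both even. So, for large $p$, there are $m$-th powers $t,t'\in\FF_p^\times$ such that the $n$ elements $t^{a-2i}$ and $t'^{\,b-2j}$ are distinct. Then $h_0=(\diag(t,t^{-1}),\diag(t',t'^{-1}))$ is a regular element of $H_0$. The module $\End(\rhob_1)\oplus\End(\rhob_2)$ is a sum of irreducible even symmetric powers, and each of these has a non-zero vector fixed by $h_0$. This gives (L2).

Finally, the image of $G_F$ in $\Gamma\times\FF_p^\times$ under $(\rhob,\bar\epsilon)$ contains $H_0\times(\FF_p^\times)^m$. An element mapping to $(h_0,t^at'^{\,b})$ satisfies (L4).
\end{proof}

{\bf Examples:} Theorem~\ref{thmc} applies to the following data.
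\begin{enumerate}
\item $a=b=1$, and $f$, $g$ are non-CM forms of distinct parallel weights of the same parity over any totally real field.
\item $f$ is attached to a non-CM elliptic curve over $\QQ$, $g=\Delta$, $a\in\{1,3,5,7,9\}$, and $b$ is any odd positive integer.
\item $f$ and $g$ are non-CM forms of parallel weights $3$ and $5$, $a$ is odd, and $b\geq1$ is arbitrary.
\end{enumerate}

\begin{thebibliography}{99}
\bibitem{AHTW} L. A'Campo, B. Hevesi, J. Thorne and D. Whitmore, \emph{Adjoint Bloch--Kato Selmer groups of regular algebraic automorphic Galois representations}, arXiv:2607.11769.
\bibitem{Al} P. Allen, \emph{Deformations of polarized automorphic Galois representations and adjoint Selmer groups}, Duke Math. J. 165 (2016).
\bibitem{ANT} P. Allen, J. Newton and J. Thorne, \emph{Automorphy lifting for residually reducible $l$-adic Galois representations, II}, Compos. Math. 156 (2020).
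\bibitem{AGIKMS} H. Atobe, W. T. Gan, A. Ichino, T. Kaletha, A. M\'inguez and S. W. Shin, \emph{Local intertwining relations and co-tempered $A$-packets of classical groups}, arXiv:2410.13504.
\bibitem{BC} J. Bella\"iche and G. Chenevier, \emph{The sign of Galois representations attached to automorphic forms for unitary groups}, Compos. Math. 147 (2011).
\bibitem{BK} S. Bloch and K. Kato, \emph{$L$-functions and Tamagawa numbers of motives}, The Grothendieck Festschrift I, Birkh\"auser, 1990.
\bibitem{BDS} S. B\"ocherer, N. Dummigan and R. Schulze-Pillot, \emph{Yoshida lifts and Selmer groups}, J. Math. Soc. Japan 64 (2012).
\bibitem{Bos} N. Boston, \emph{Families of Galois representations: increasing the ramification}, Duke Math. J. 66 (1992).
\bibitem{BH} W. Bruns and J. Herzog, \emph{Cohen--Macaulay rings}, Cambridge University Press, 1993.
\bibitem{Ca1} A. Caraiani, \emph{Local-global compatibility and the action of monodromy on nearby cycles}, Duke Math. J. 161 (2012).
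\bibitem{Ca2} A. Caraiani, \emph{Monodromy and local-global compatibility for $l=p$}, Algebra Number Theory 8 (2014).
\bibitem{CHT} L. Clozel, M. Harris and R. Taylor, \emph{Automorphy for some $l$-adic lifts of automorphic mod $l$ Galois representations}, Publ. Math. IH\'ES 108 (2008).
\bibitem{D} S. V. Deo, \emph{Effect of increasing the ramification on pseudo-deformation rings}, arXiv preprint, 2019.
\bibitem{Di} M. Dimitrov, \emph{Galois representations modulo $p$ and cohomology of Hilbert modular varieties}, Ann. Sci. \'Ec. Norm. Sup\'er. 38 (2005).
\bibitem{DT} A. Dotto and J. Thorne, \emph{On the modularity of residually reducible Galois representations of rank 2}, arXiv:2610.41764.
\bibitem{HD} C. Halleck-Dub\'e, \emph{The weighted fundamental lemma for non-split groups}, arXiv:2611.26750.
\bibitem{KMSW} T. Kaletha, A. M\'inguez, S. W. Shin and P.-J. White, \emph{Endoscopic classification of representations: inner forms of unitary groups}, arXiv:1409.3731.
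\bibitem{KLZ} G. Kings, D. Loeffler and S. Zerbes, \emph{Rankin--Eisenstein classes and explicit reciprocity laws}, Camb. J. Math. 5 (2017).
\bibitem{Ki} M. Kisin, \emph{Potentially semi-stable deformation rings}, J. Amer. Math. Soc. 21 (2008).
\bibitem{LTXZZ} Y. Liu, Y. Tian, L. Xiao, W. Zhang and X. Zhu, \emph{On the Beilinson--Bloch--Kato conjecture for Rankin--Selberg motives}, Invent. Math. 228 (2022).
\bibitem{LZ} D. Loeffler and S. Zerbes, \emph{On the Bloch--Kato conjecture for $\mathrm{GSp}(4)\times\mathrm{GL}(2)$}, arXiv:2106.14511.
\bibitem{Mac} I. G. Macdonald, \emph{Symmetric functions and Hall polynomials}, second edition, Oxford University Press, 1995.
\bibitem{Ma} J. Manning, \emph{Patching and multiplicity $2^k$ for Shimura curves}, Algebra Number Theory 15 (2021).
\bibitem{Mi} J. S. Milne, \emph{Arithmetic duality theorems}, second edition, 2006.
\bibitem{Mok} C. P. Mok, \emph{Endoscopic classification of representations of quasi-split unitary groups}, Mem. Amer. Math. Soc. 235 (2015).
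\bibitem{NT1} J. Newton and J. Thorne, \emph{Adjoint Selmer groups of automorphic Galois representations of unitary type}, J. Eur. Math. Soc. 25 (2023).
\bibitem{NT2} J. Newton and J. Thorne, \emph{Symmetric power functoriality for Hilbert modular forms}, arXiv:2212.03595.
\bibitem{Ri} K. Ribet, \emph{Congruence relations between modular forms}, Proceedings of the ICM, Warsaw, 1983.
\bibitem{Sh} F. Shahidi, \emph{On certain $L$-functions}, Amer. J. Math. 103 (1981).
\bibitem{Th} J. Thorne, \emph{Automorphy lifting for residually reducible $l$-adic Galois representations}, J. Amer. Math. Soc. 28 (2015).
\bibitem{WWE} P. Wake and C. Wang-Erickson, \emph{The rank of Mazur's Eisenstein ideal}, Duke Math. J. 169 (2020).
\end{thebibliography}

\end{document}
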